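\documentclass[12pt]{extarticle}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\tn}{\theta_{\mathrm{null}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\IC}{\mathit{IC}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}

\title{\textbf{On the Schottky problem for Jacobians with a vanishing theta null in higher genus}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
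We prove that a principally polarized abelian variety of dimension $g\geq 6$ is the Jacobian of a curve with a base point free semicanonical pencil if and only if its theta divisor has the singularity $x_1^2+x_2^2+x_3^2+(w_1^2+\dots+w_{g-3}^2)^2=0$ at a point of order two. No global hypothesis on the abelian variety is needed. We also show that in every genus the Jacobians with a vanishing theta null form an irreducible component of the locus of vanishing theta nulls of rank at most three. This was asked by Grushevsky and Salvati Manni, and proved in genus five by Agostini and Chua.
\end{abstract}

\section{Introduction}

The \emph{Schottky problem} is to decide which principally polarized abelian varieties (ppavs) in $\mathcal{A}_g$ belong to the Jacobian locus $\mathcal{J}_g$. Its \emph{weak} form allows the answer to have additional irreducible components. Weak solutions in all genera were given by Andreotti and Mayer \cite{AM}, through the condition $\dim\Sing\Theta\geq g-4$, and by Farkas, Grushevsky and Salvati Manni \cite{FGSM}, through theta constants. The Andreotti--Mayer locus does have additional components \cite{Deb}. On the other hand, the condition $\dim\Sing\Theta=g-3$ characterizes hyperelliptic Jacobians, by recent work of Huang and Jiang \cite{HJ} and of Meng and Popa \cite{MeP}, building on Chen \cite{Chen}.

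This paper concerns ppavs with a \emph{vanishing theta null}, that is, an even two-torsion point $p$ on the theta divisor. They form a divisor $\tn\subseteq\mathcal{A}_g$. If we translate $p$ to the origin, the theta function becomes even, with Taylor expansion
\[
\theta=q+f_4+f_6+\cdots,\qquad \deg q=2,\quad \deg f_k=k.
\]
Let $\tn^3$ be the locus where $q$ has rank at most three for some vanishing theta null. By Kempf's theorem \cite{Kem} it contains $\mathcal{J}_g\cap\tn$. Grushevsky and Salvati Manni \cite{GSM} showed that the two loci coincide for $g=4$, as conjectured by H.~Farkas, and asked whether one is a component of the other in general. Agostini and Chua \cite{AC} proved this for $g=5$ by degeneration. We first extend their theorem to all genera.

\begin{theorem}\label{thm:weak}
For every $g\geq4$, the locus $\mathcal{J}_g\cap\tn$ is an irreducible component of $\tn^3$.
\end{theorem}

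Our main result goes further: it recognizes an individual Jacobian from the germ of $\Theta$ at $p$, with no additional components. A \emph{semicanonical pencil} is a theta characteristic $\kappa$ with $h^0(\kappa)=2$. On a general curve with a vanishing theta null it is base point free.

\begin{theorem}\label{thm:main}
Let $(A,\Theta)$ be a complex ppav of dimension $g\geq6$ with a vanishing theta null $p$. The following are equivalent.
\begin{enumerate}
\item $(A,\Theta)$ is the Jacobian of a smooth curve, and $p$ is a base point free semicanonical pencil.
\item The quadric $q$ has rank three, the restriction of $f_4$ to $\ker q$ is the square of a nondegenerate quadratic form, and $\dim_p\Sing\Theta\geq g-4$.
\item The germ $(\Theta,p)$ is analytically isomorphic to
\[
\{x_1^2+x_2^2+x_3^2+(w_1^2+\dots+w_{g-3}^2)^2=0\}\subseteq(\C^g,0).
\]
\end{enumerate}
\end{theorem}

We do not assume that $A$ is simple or general in a family, and much of the work goes into handling abelian subvarieties. The condition on $f_4$ cannot be omitted, even for indecomposable ppavs (Example~\ref{ex}). We do not characterize pencils with base points or theta nulls of higher multiplicity. The proof needs the quadric in (2) to be irreducible, which is why $g\geq6$.

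Theorem~\ref{thm:weak} follows from a computation of $f_4$ and the heat equation, in the manner of \cite{AM}. For Theorem~\ref{thm:main} we start from an idea of \cite{HJ,MeP}: the evenness of second order theta functions turns vanishing theorems for $2\Theta$ into vanishing theorems for $\Theta$. In our situation the vanishing for $2\Theta$ fails. Hodge theory and the shape of the singularity at $p$ show that the failure which matters is caused by closed three-forms with a double pole on $\Theta$. This produces such a form, together with a surface of translates of $\Theta$ that contain the large components of $\Sing\Theta$. A second use of evenness shows that these translates meet $\Theta$ reducibly. We finish with an argument of Grushevsky and Shatsila \cite{GS} and Schreieder's criterion \cite{Sch1}.

\section{Preliminaries}

Write $A=T/\Lambda$, with coordinates $z_j$ on $T=\C^g$ that are orthonormal for the polarization. Let $\Theta=\{\theta=0\}$ with $\theta$ even, and set
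\[
L=\cO_A(\Theta),\quad \theta_b(z)=\theta(z+b),\quad \Theta_b=\{\theta_b=0\},\quad L_b=\cO_A(\Theta_b)=L\otimes P_b .
\]
We give $P_b$ its unitary flat connection, and we often omit tensor signs. The evenness of second order theta functions says that
\begin{equation}\label{eq:even}
\text{every section of } LL_{-a}\text{ is invariant under } z\mapsto a-z .
\end{equation}
The \emph{theta-dual} \cite{PP} of a reduced subscheme $Y$ is the scheme
\[
V(Y)=\{b\mid\theta(y+b)=0\text{ for all }y\in Y\}.
\]
A subvariety $Y$ is \emph{geometrically nondegenerate} if $\dim(Y+F)=\min(g,\dim Y+\dim F)$ for all abelian subvarieties $F$.

\begin{theorem}\label{thm:known}
Let $(A,\Theta)$ be indecomposable.
\begin{enumerate}
\item \cite{EL} The divisor $\Theta$ is normal with rational singularities.
\item \cite{HJ,MeP} If $\dim\Sing\Theta=g-3$, then $A$ is a hyperelliptic Jacobian.
\item \cite{HJ,MeP,Sch2} Let $Y\neq\emptyset$ be a subscheme of dimension $k\leq g-2$ with $H^i(I_YL^2P_b)=0$ for all $i>0$ and all $b$. Then $Y$ is integral, and $\Theta=Y+Y'$ with $Y'$ irreducible of dimension $g-1-k$. Both $Y$ and $Y'$ are geometrically nondegenerate.
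\item \cite{Sch1} If $\Theta$ is the sum of a curve and a subvariety of dimension $g-2$, then $A$ is the Jacobian of a smooth curve.
\item \cite[Lemmas 7 and 8]{Sch1} A resolution $\widetilde\Theta$ satisfies $\Pic^0(\widetilde\Theta)=\Pic^0(A)$, and $H^0(\widetilde\Theta,L_b)=\C\theta_b$ for $b\neq0$.
\end{enumerate}
\end{theorem}

We also need a theorem of Ax \cite[Theorem 1]{Ax}. Suppose that a holomorphic arc in $A$ is everywhere tangent to a subspace $U\subseteq T$. Let $Y$ be its Zariski closure, and $F$ the abelian subvariety generated by $Y-Y$. Then
\begin{equation}\label{eq:ax}
\dim(TF+U)<\dim Y+\dim U .
\end{equation}
Finally, we use the Auslander--Buchsbaum formula in the following form. Let $F_\ell\to\dots\to F_0$, with $F_\ell\neq0$, be a minimal free complex over a noetherian local ring $R$. If its highest nonzero homology is $H_j$, and $H_j$ has depth zero, then
\begin{equation}\label{eq:AB}
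\ell=j+\operatorname{depth}R .
\end{equation}

\section{The quartic term at a point of order two}

We write $W=\ker q\subseteq T$.

\begin{proposition}\label{prop:quartic}
Let $\kappa$ be a semicanonical pencil with base divisor $E$ on a curve $C$. Then $q$ has rank three and $f_4|_W=r^2$, where $r$ is a quadratic form of corank $\deg E$.
\end{proposition}

\begin{proof}
Let $s_0,s_1$ be a basis of $H^0(\kappa)$, and view $v\in T$ as a $(0,1)$-form. The operator $\bar\partial+v$ on $\kappa$ reduces to a map $M(v)\colon H^0(\kappa)\to H^1(\kappa)=H^0(\kappa)^*$, and $\theta=\det M$ up to a unit \cite{Kem}. The linear part of $M_{ij}$ is $\int vs_is_j$. Hence $q$ has rank three, and $W$ is the annihilator of $s_0^2,s_0s_1,s_1^2$.

For $v\in W$ choose smooth sections with $\bar\partial\dot s_j=-vs_j$. Then
\[
M_{ij}(tv)=t^2\int vs_i\dot s_j+O(t^3),
\]
and the leading matrix is skew by Stokes' theorem. The form $\omega_v=s_0\dot s_1-s_1\dot s_0$ is holomorphic. Up to a constant, we get $f_4|_W=r^2$ for the symmetric bilinear form $r(v,v')=\int v'\omega_v$.

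Now $v\in\ker r$ exactly when $\omega_v\in\langle s_0^2,s_0s_1,s_1^2\rangle$, that is, when the $\dot s_j$ can be chosen with $\omega_v=0$. This means that $\dot s_j=hs_j$ for a smooth section $h$ of $\cO(E)$ with $\bar\partial h=-v$. So $\ker r$ is the kernel of $H^1(\cO)\to H^1(\cO(E))$. It has dimension $\deg E$, because $h^0(E)=1$.
\end{proof}

\begin{proposition}\label{prop:smooth}
Suppose that $q$ has rank three and $f_4|_W=r^2$ with $r$ nondegenerate. In the Siegel upper half-space, the locus where this theta constant vanishes with $\operatorname{rk}q\leq3$ is then smooth of dimension $3g-4$ at the given point.
\end{proposition}

\begin{proof}
The locus is cut out by $\theta(0)$ and by the Schur complement of an invertible $3\times3$ block of $q$. By the heat equation, a tangent vector $\xi\in\operatorname{Sym}^2T$ acts on $\theta$ as a constant multiple of the second order operator $\partial_\xi$. So the differential of our equations is
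\[
\xi\longmapsto(\partial_\xi q,\ (\partial_\xi f_4)|_W)\in\C\oplus\operatorname{Sym}^2W^* .
\]
The first component is nonzero, and it vanishes on $\operatorname{Sym}^2W$. If $r=\sum w_i^2$, then
\[
\sum\xi_{ij}\partial_i\partial_j(r^2)=8\sum\xi_{ij}w_iw_j+4\operatorname{tr}(\xi)\,r ,
\]
so the second component is bijective on $\operatorname{Sym}^2W$. The differential is therefore onto, and $\binom{g+1}2-1-\binom{g-2}2=3g-4$.
\end{proof}

From now on, until Section~\ref{sec:concl}, \emph{we assume that $g\geq6$ and that condition (2) of Theorem~\ref{thm:main} holds at $p=0$}. We put $d=g-4$.

The equivariant splitting lemma gives odd coordinates in which $\theta=u_1^2+u_2^2+u_3^2+f(w)$, with $f$ even and $f=r^2+O(|w|^6)$. The condition on $\Sing\Theta$ says that $f$ has a multiple factor. Since $r$ is irreducible, $f$ is a square:
\begin{equation}\label{eq:normal}
\theta=u_1^2+u_2^2+u_3^2+u_4^2,\qquad u_1,u_2,u_3\text{ odd},\qquad u_4=r+O(|w|^4)\text{ even}.
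\end{equation}
Thus a single component $Z=-Z$ of $\Sing\Theta$ passes through $0$. It is locally given by $u_1=\dots=u_4=0$, it has dimension $d$, and $0$ is an ordinary double point of $Z$. In particular $Z$ has finite stabilizer.

It follows that $A$ is indecomposable: otherwise either $\operatorname{rk}q\leq2$, or $Z$ is invariant under a factor. Also $\dim\Sing\Theta=d$, by Theorem~\ref{thm:known}(1),(2), because the singular locus of a hyperelliptic theta divisor has pure dimension $g-3$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item If $y\in Z$ tends to $0$ in the direction $w$, where $r(w)=0$, then $T_yZ$ tends to the hyperplane $\ker r(w,\cdot)$ of $W$. These hyperplanes span $W$ and have zero intersection.
\item The tangent cone to $V(Z)$ at $0$ meets $W$ only at $0$, so it maps finitely to the cone $\{q=0\}\subseteq T/W$. In particular $\dim_0V(Z)\leq2$, and an abelian subvariety $B\subseteq V(Z)$ satisfies $\dim B\leq1$ and $TB\cap W=0$.
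\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:normal}. For (2), the tangent cone lies on the Hessian quadric $H_y$ of $\theta$ at every $y\in Z$. For $v\in W$ and $i\leq3$, parity gives $\partial_vu_i=O(|y|^2)$. Hence $H_y(v,v)=8r(y,v)^2+O(|y|^3)$, which vanishes on $Z$ only if $v=0$.
\end{proof}

\section{Hodge theory of the singular locus}

\subsection{The first Hodge ideal}

Consider the mixed Hodge module $M=\cO_A(*\Theta)$ \cite{Sai}. We have $F_0M=L$ and $F_1M=I_1L^2$, where $I_1$ is the first Hodge ideal.

\begin{lemma}\label{lem:I1}
The ideal $I_1$ is trivial away from at most one point.
\end{lemma}

\begin{proof}
By \cite[Theorem 28.2]{MP}, Theorem~\ref{thm:known}(3) applies to the zero scheme $Y$ of $I_1$. Suppose that $k=\dim Y\geq1$. Since $Y=-Y$, we have $\Theta=Y+Y'=Y-Y'$.

For general $(x,b)\in Y\times Y'$, the tangent hyperplanes to $\Theta$ at $x\pm b$ both equal $T_xY+T_bY'$. So $d\theta(x+b)=\mu\,d\theta(x-b)$. On a product of resolutions of $Y$ and $Y'$, the factor $\mu$ is a rational section of a line bundle whose restriction to the fiber over $b$ is $P_{2b}$. This restriction varies with $b$, because $Y$ generates $A$. Hence some component $D$ of the divisor of $\mu$ dominates both factors. On $D$ one of the maps $x\pm b$ takes values in $\Sing\Theta$. As $\dim D=d+2$, we get $\dim(T_xY\cap T_bY')\geq2$ generically on $D$.

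Take $b$ very general and $U=T_bY'$. The fiber $D_b$ is a divisor in $Y$ whose general tangent space meets $U$, so it contains an arc tangent to $U$. By \eqref{eq:ax} and the nondegeneracy of $Y'$, there is an abelian subvariety $F$ with $\min(k+1,\dim F)<\min(k-1,\dim F)$. This is absurd.
\end{proof}

The ideal $I_1$ is trivial exactly where the minimal exponent is at least $2$, and this property passes to general transversal slices. A singular point in four variables has it only if it is a node \cite{DM}. Let $X^\circ$ be the set of singular points near which $\theta$ is a sum of squares of four local coordinates. By the lemma, $X^\circ$ is dense in every $d$-dimensional component of $\Sing\Theta$.

Let $M'=W_{g+1}M$, so that $M'/\cO_A=\IC$ is the intersection complex of $\Theta$, and let $N=M/M'$. Rationality of the singularities gives $F_0M'=L$. Write $F_1M'=I'L^2$. Let $X$ be the \emph{reduced} zero locus of $I'$, and $I$ its ideal. Along $X^\circ$, the module $N$ is the delta module generated by $1/\theta^2$. Hence
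\[
X^\circ\subseteq X=-X\subseteq\Sing\Theta .
\]
The lowest Hodge piece $F_1N=(I_1/I')L^2$ lies in the largest submodule of $N$ supported on $X$, so it is killed by $I$. By Lemma~\ref{lem:I1}, $I/I'$ has finite length. Therefore $H^i(I'LL_{-a})\to H^i(ILL_{-a})$ is onto for $i=1$ and bijective for $i\geq2$.

\subsection{Intersection cohomology}

Let $\IH_a^{p,q}$ be the Hodge pieces of $\IH^*(\Theta,P_{-a})$. The second graded piece of the de Rham complex of $\IC$ is
\[
\cG=[\,T\otimes L/\cO_A\longrightarrow I'L^2/L\,]\quad\text{in degrees $-1,0$},\qquad H^i(\cG P_{-a})=\IH_a^{g-2,i+1}.
\]
For $v\in T$ put $\bar e_v=\sum v_jd\bar z_j$ and $e_v=\sum\bar v_jdz_j$. Up to a constant, $\bar e_v\in H^1(\cO_A)$ is the derivative of $P_{-a}$ in the direction $v$. We record three facts.
\begin{enumerate}
\item[(H1)] Let $a\neq0$. Then $H^i(\cG P_{-a})=H^i(I'LL_{-a})$ for $i\geq1$. For $i=0$ it is the quotient of $H^0(I'LL_{-a})$ by the span of $\theta\theta_{-a}$ and the sections $\theta\partial_j\theta_{-a}-\theta_{-a}\partial_j\theta$. This follows from the shape of $\cG$.
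\item[(H2)] Let $a\neq0$ and $k<g$. Since $\Theta$ has rational singularities, $\IH_a^{j,0}=0$ for $j<g-1$. So the classes in $\IH_a^{k-2,1}$ are primitive. They are represented by closed $P_{-a}$-valued $k$-forms $s/\theta^2$, where $s$ has coefficients in $H^0(I'LL_{-a})$. Indeed, the relevant step of the Hodge filtration of the de Rham complex of $M'P_{-a}$ begins with $\Omega^{k-1}L_{-a}\to\Omega^kI'LL_{-a}$, and its first term has no higher cohomology.
\item[(H3)] The loci $\{a\mid\dim H^i(\cG P_{-a})\geq n\}$, for $n\geq1$, are finite unions of translates of abelian subvarieties of codimension at least $i$. For small $v$, the complex $(H^\bullet(\cG P_{-a}),\bar e_v)$ computes $H^\bullet(\cG P_{-a-v})$. This is generic vanishing and linearity \cite{GL,CH,PS}; by the decomposition theorem, $\cG$ is a shifted summand of the direct image of $\Omega^{g-2}_{\widetilde\Theta}$.
\end{enumerate}
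We will use (H3) in the following form, for $v\neq0$ and $i\geq2$:
\begin{equation}\label{eq:linear}
(H^\bullet(ILL_{-a}),\bar e_v)\text{ not exact in degree }i\ \Longrightarrow\ H^i(\cG P_{-a-tv})\neq0\text{ for all }t.
\end{equation}
For $a\neq0$ this follows from (H1). For $a=0$, the Gysin map $H^i(\cG)\to T\otimes H^{i+2}(\cO_A)$ is onto for $i\geq0$ by hard Lefschetz, and its kernel is $H^i(I'L^2)$ for $i\geq1$. Since $(H^\bullet(\cO_A),\bar e_v)$ is exact, \eqref{eq:linear} holds in this case too.

For an abelian subvariety $B$, let $e(B)$ be the dimension of the image of $Z$ in $A/B$.

\begin{lemma}\label{lem:bound}
If $B\neq0$ and $H^i(\cG P_{-a})\neq0$ for all $a$ in a translate of $B$, then $i\leq e(B)+1$.
\end{lemma}

\begin{proof}
We may assume $i\geq1$. By (H1) we have $i\leq d+1$, so we may also assume $e(B)<d$. Let $F$ be the abelian subvariety complementary to $B$, let $n=\dim F$, and let $\pi\colon A\to A/F$ be the projection. The bundles $P_b$ with $b\in B$ are those pulled back from $A/F$.

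By generic vanishing on $A/F$, for general $a$ in the translate some simple summand of ${}^pR^i\pi_*(\IC\otimes P_{-a})$ has nonzero cohomology. Let $Y$ be its support. Computing the stalk at a general point of $Y$, we find a stratum $S\subseteq\Theta$, meeting the fiber in dimension $\varphi$, such that
\[
i-\dim Y\leq2\varphi-\dim S,\qquad \varphi+\dim Y\leq\dim S .
\]
The first inequality is strict unless $S$ is open. So $i\leq\varphi$, and equality forces $Y=A/F$ and $\varphi=n-1$. In that case the summand is the top cohomology of the general fibers, which are normal ample divisors in $F$. By Lefschetz it is a flat line bundle on $A/F$, which has no cohomology for general $a$. Hence $i\leq\varphi-1$. Thus $i\leq n-1$, and $i\leq n-2$ if $\Theta$ contains no translate of $F$.

Since $e(B)<d$, Lemma~\ref{lem:local}(1) gives $TB\cap W\neq0$. It then gives $\dim(TB+T_yZ)\geq g-3$ for general $y$, that is, $e(B)\geq n-3$. It remains to treat the case $e(B)=n-3$.

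In this case a general fiber of $Z\to A/B$ is a divisor $E$ in a translate of $B$. It is ample, because $Z$ has finite stabilizer. The translate is not contained in $\Theta$, by Lemma~\ref{lem:local}(2), so $\Theta$ cuts on it a divisor containing $2E$. Hence $L|_B$ is a product of two ample bundles, and it is base point free. The sections $\theta_x|_B$ with $x\in F$ span $H^0(L|_B)$, since their span is invariant under the theta group. So $\Theta$ contains no translate of $F$, and $i\leq n-2$.
\end{proof}

\subsection{Periods of three-forms}

Let $j\colon A\setminus\Theta\to A$ be the inclusion, and $\cL=R^3j_*\C$. The dual $\mathbb{D}N$ is the kernel of $\C_\Theta[g-1]\to\IC$, a perverse sheaf with $d$-dimensional support. It follows that
\[
R^1j_*\C=\C_\Theta,\qquad R^2j_*\C=0,\qquad \cL=\cH^{-d}(\mathbb{D}N).
\]
In particular, the support of a section of $\cL\otimes P_a$ is a union of $d$-dimensional components of $X$.

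On $X^\circ$ the sheaf $\cL$ has rank one and monodromy $\pm1$. It is dual to the class of the small real sphere $\sum u_i^2=\epsilon$ in a transversal slice. A closed $P_a$-valued three-form on $A\setminus\Theta$ defines a section of $\cL\otimes P_a$, which we call its \emph{period}. Suppose the form is $s/\theta^2$, with the coefficients of $s$ vanishing on $X^\circ$. By Stokes' theorem, its period at $z\in X^\circ$ is nonzero if and only if $ds(z)\neq0$.

Put $\omega_X=\mathcal{E}xt^4(\cO_X,\cO_A)$ and
\[
H_a=H^0(\omega_XL^{-1}L_{-a}^{-1})=H^{d+1}(ILL_{-a})^* .
\]

\begin{lemma}\label{lem:periods}
\begin{enumerate}
\item There is an isomorphism $H^0(\cL\otimes P_a)\cong H_a$. On $X^\circ$ it is $\mu\mapsto\mu/\sqrt{\det H}$, where $H$ is the Hessian of $\theta$ on the normal bundle.
\item For $\mu\in H^0(\cL\otimes P_a)$, let $F_\mu$ be the abelian subvariety generated by the sets $Y-Y$, where $Y$ runs over the components of the support of $\mu$. Then $P_a|_{F_\mu}$ is torsion, of order bounded independently of $a$ and $\mu$. If it is trivial, then $\cL$ has a section with the same support as $\mu$.
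\item If $\cL$ has a global section that is nonzero along $Z$, then there is a closed untwisted three-form $s/\theta^2$ with nonzero period along $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The space $H^0(\cL\otimes P_a)$ is dual to the de Rham cohomology group $H^d(NP_{-a})$. This group is a quotient of the top compactly supported cohomology of a unitary local system on $X^\circ$. So it equals its lowest Hodge piece $H^d(F_1N\otimes P_{-a})$, which is $H^d(\cO_XLL_{-a})=H_a^*$ by Lemma~\ref{lem:I1}. On $X^\circ$ the pairing is the residue along the vanishing sphere, and the residue of $dz/\theta^2$ is a constant multiple of $1/\sqrt{\det H}$.

(2) The local system $P_a^2$ is trivial on each $Y\cap X^\circ$. The fundamental groups of these sets generate a subgroup of finite index in $\pi_1(F_\mu)$, and there are finitely many possible supports. The last claim holds because the support lies in finitely many translates of $F_\mu$.

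(3) By \eqref{eq:normal}, the involution $-1$ acts on $(u_1,\dots,u_4)$ with determinant $-1$. So the anti-invariant part $\mu$ of the section is still nonzero along $Z$. In the Leray spectral sequence of $j$, the obstructions to lifting $\mu$ to $H^3(A\setminus\Theta)$ lie in $\ker(H^3(\Theta)\to H^5(A))$ and in a quotient of $H^4(A)$. The first group is zero by the Lefschetz theorems, and $-1$ acts trivially on the second. So $\mu$ lifts.

The period at a point of $X^\circ$ is a morphism of mixed Hodge structures to $\C(-2)$. It is therefore nonzero on $F^2H^3(A\setminus\Theta)$. As in (H2), these classes are represented by forms with a double pole.
\end{proof}

\section{Jacobians with a vanishing theta null}

We show that $A$ is a Jacobian in three steps.
\begin{enumerate}
\item Determine the cohomology of $IL_b$ for $b\notin V(Z)$.
\item Deduce that $V(X)$ is a surface at $0$, and that there is an untwisted three-form with nonzero period along $Z$.
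\item Use this form to show that $\Theta\cap\Theta_b$ is reducible for $b\in V(X)\setminus\{0\}$.
\end{enumerate}

\subsection{A vanishing theorem}

\begin{proposition}\label{prop:vanishing}
There is a finite set $K\subseteq A$ with the following properties.
\begin{enumerate}
\item If $a\in K$, then $Z+a\subseteq X$. If moreover $a\neq0$, there is a closed $P_{-a}$-valued three-form $s/\theta^2$ with nonzero period along $Z$.
\item Let $y\in Z$ be general, and let $b$ be any point with $\theta(y+b)\neq0$. Then $H^i(IL_b)=0$ for $i\neq d+1$. The space $H^0(\omega_XL_b^{-1})=H^{d+1}(IL_b)^*$ is spanned by the products $\sigma\theta_{-a-b}$ with $a\in K$ and $\sigma\in H_a$. No nonzero element of it vanishes at all the points $a-y$, $a\in K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m\colon A\times A\to A$ be the sum, and $S=Rm_*(IL\boxtimes L)$. The derived fiber of $S$ at $a$ is $R\Gamma(ILL_{-a})$. By (H3), the dual of $S$ is a sheaf. We denote by $Z^\circ$ a smooth dense open subset of $Z$, which we shrink freely.

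\emph{Step 1: the class $\delta$.} Let $\varepsilon\colon m^*S\to IL\boxtimes L$ be the adjunction map, and let $\varepsilon'\colon m^*S\to L\boxtimes IL$ be obtained from it by exchanging the factors. As in \cite{HJ,MeP}, \eqref{eq:even} shows that $\varepsilon$ and $\varepsilon'$ agree as maps to $L\boxtimes L$. The second of these maps vanishes on $A\times Z^\circ$. So on $A\times Z^\circ$ the map $\varepsilon$ factors through a morphism
\[
\delta\colon m^*S\longrightarrow(L\boxtimes L)|_{X\times Z^\circ}[-1].
\]
Equivalently $\delta\in\mathbb{H}^{-1}(F_\bullet)$, where $F_\bullet$ is the derived restriction of $m^*S^\vee\otimes(L\boxtimes L)$ to $X\times Z^\circ$.

Near a point $(x,y)$, with $a=x+y$, we represent $S$ by a minimal free complex. Then $F_i=H^i(ILL_{-a})^*\otimes\cO$, and the linear part of the differential $\partial$ of $S$ in the direction $v$ is $\bar e_v$. Locally on $A\times A$ we have $\varepsilon-\varepsilon'=h\circ\partial$. Since $S^\vee$ is a sheaf, the local lift of $\varepsilon$ is unique, so $h$ represents $\delta$ up to sign. Let $\delta_0\in H^1(ILL_{-a})^*$ be the value of $h$ at $(x,y)$.

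For $s\in H^0(ILL_{-a})$, the function $\varepsilon(s)$ vanishes on $X\times A$ and equals $s$ on $m^{-1}(a)$. So its differential at $(x,y)$ is $(ds(x),0)$. Similarly, the differential of $\varepsilon'(s)$ is $(0,ds(y))$. Hence, up to a fixed nonzero constant,
\begin{equation}\label{eq:delta}
\delta_0(\bar e_vs)=\partial_vs(x)=-\partial_vs(y).
\end{equation}

\emph{Step 2: the support of $\delta$.} After shrinking $Z^\circ$, all associated subvarieties of the homology sheaves of $F_\bullet$ dominate $Z$. Suppose that the highest nonzero homology is $H_j$ with $j\geq1$, and let $D$ be an associated subvariety of $H_j$. Let $B$ be the smallest abelian subvariety with a translate containing $m(D)$, and put $e=e(B)$.

At the generic point of $D$, the minimal complex has length $\ell\leq e+1$. For $B\neq0$ this follows from (H3) and Lemma~\ref{lem:bound}; for $B=0$ it holds because $\dim X=d=e$. Let $D_1$ be the closure of the image of $D$ in $X$, and $D_x\subseteq Z$ a general fiber over it. The depth of $X\times Z^\circ$ along $D$ is the depth of $X$ along $D_1$ plus $\operatorname{codim}_ZD_x$. This codimension is at least $e$, since $D_x$ lies in a translate of $B$ and passes through a general point of $Z$.

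Now \eqref{eq:AB} forces $j=1$ and $\ell=e+1$. It also shows that $D_1$ is a component of $X$, and that $D_x$ has codimension exactly $e$. In particular, $\delta$ is a section of $H_1(F_\bullet)$. From now on $D$ is a component of its support, $(x,y)$ is a general point of $D$, and $a=x+y$.

\emph{Step 3: $\delta_0\neq0$.} Take an $e$-dimensional slice of $Z$ at $y$, transversal to $D_x$, with local ring $(R,\mathfrak m)$. On it $\delta$ gives a nonzero element of $H^0_{\mathfrak m}(Q)$, where $Q=\operatorname{coker}(F_2\otimes R\to F_1\otimes R)$.

Let $v\neq0$ be tangent to the slice, and suppose that the linear part of the complex is not exact at $v$ in a degree $i\geq2$. By \eqref{eq:linear} and Lemma~\ref{lem:bound}, $v$ is tangent to one of finitely many abelian subvarieties $B'$ with $e(B')\geq i-1$. These contain $B$, because $a$ is general in $m(D)$. So such vectors form a set of codimension at least $i-1$ in the tangent space of the slice. By \eqref{eq:AB}, the linear part of $F_{e+1}\to\dots\to F_1$ is acyclic over $\operatorname{gr}R$. It is then a linear resolution of $\operatorname{gr}Q$.

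Consequently $H^0_{\mathfrak m}(\operatorname{gr}Q)$ is concentrated in degree zero, and it equals the socle $\operatorname{Tor}_e(\operatorname{gr}Q,\C)$. Taking initial forms, we obtain
\begin{equation}\label{eq:socle}
\mathfrak m\delta=0,\qquad 0\neq\delta_0=\sigma\circ\bar e_{v_1}\cdots\bar e_{v_e},
\end{equation}
where $\sigma\in H^{e+1}(ILL_{-a})^*$ and $v_1,\dots,v_e$ span the tangent space of the slice.

\emph{Step 4: $e=d$.} We may assume $a\neq0$. By (H1) and Poincar\'e duality, $\delta_0=\int(\cdot)\wedge\bar\xi$ for a nonzero class $\xi\in\IH_a^{g-3,1}$. By (H2), $\xi$ is represented by a closed form $\iota_\Xi(dz_1\cdots dz_g)/\theta^2$, where $\Xi=\sum s_j\partial_j$ and $s_j\in H^0(I'LL_{-a})$. The class of $s_j$ is $dz_j\wedge\xi$. Since $\xi$ is primitive, the Hodge--Riemann relations give $\sum_j\delta_0(d\bar z_j\,s_j)\neq0$. By \eqref{eq:delta},
\begin{equation}\label{eq:div}
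\dv\Xi(y)=-\dv\Xi(x)\neq0 .
\end{equation}
Let $\Xi_0$ be the endomorphism of $T/T_yZ$ induced by the linear part of $\Xi$ at $y$. Closedness reads $\theta\dv\Xi=2\,\Xi\theta$, and its quadratic part is
\[
4H_y(\Xi_0u,u)=\dv\Xi(y)\,H_y(u,u).
\]
So \emph{every vector that is $H_y$-orthogonal to the image of $\Xi_0$ is isotropic}.

Next, $\delta_0\circ\bar e_v=0$ for $v\in TB+T_yZ$. For $T_yZ$ this is \eqref{eq:delta}. For $TB$ it follows from (H3), since the dimensions of the groups $H^i(\cG P_{-a})$ are locally constant along $a+B$. Hence $e_v\wedge\xi=0$ for these $v$, and $\sum\bar v_js_j$ lies in the span described in (H1). Both $\theta$ and $\theta_{-a}$ are singular at $y$, so all sections in that span have zero differential at $y$. Thus the linear part of $\Xi$ takes values in the Hermitian complement $(TB+T_yZ)^\perp$.

Suppose that $0\neq v\in TB\cap W$. As $D$ dominates $Z$, we can let $y$ tend to $0$ in a general direction. Then $(\C v+T_yZ)^\perp$ tends to $W^\perp$, by Lemma~\ref{lem:local}(1). Use $du_1,\dots,du_4$ as coordinates on $T/T_yZ$, so that $H_y$ is twice the sum of their squares. Since $du_4$ tends to zero, the image of $\Xi_0$ lies in a hyperplane that tends to $\{du_4=0\}$. The line orthogonal to such a hyperplane is not isotropic, which is a contradiction. So $TB\cap W=0$, and $e=d$.

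\emph{Step 5: conclusion.} Now $D_x$ is finite, so $\dim D_1=d$ and $x\in X^\circ$. Suppose that $a\neq0$. By \eqref{eq:socle}, $\xi=e_{v_1}\cdots e_{v_d}\wedge c$ with $c\in\IH_a^{1,1}$. Represent $c$ by a closed three-form $s/\theta^2$. By \eqref{eq:div}, $ds$ is nonzero at $x$ and $y$, so the period $\mu$ of this form is nonzero along $D_1$ and $Z$. Then $a\in D_1+Z$ lies in a fixed translate of $F_\mu$. Moreover $P_a|_{F_\mu}$ lies in a finite set, by Lemma~\ref{lem:periods}(2). Only finitely many $a$ satisfy both conditions.

So in all cases $m$ is constant on $D$, that is, $D=\{(a-y,y)\}$. Let $K$ be the set of these constants. Part (1) follows.

Fix a general $y$. The section $\delta$ is supported at the smooth points $a-y$ of $X$, and by \eqref{eq:socle} it is killed by their maximal ideals. Hence the restriction of $\varepsilon$ to $A\times\{y\}$ gives a factorization
\[
S\longrightarrow\bigoplus_{a\in K}\C_a[-d-1]\longrightarrow t_{y*}(IL)\otimes L|_y ,
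\]
where $t_y$ is translation by $y$. The first map is given by elements of the spaces $H_a$, and the second by the socles of the modules $H^d_{a-y}(\cO_X)$. Twist by $P_b$ and take cohomology. By the K\"unneth formula $H^i(SP_b)=H^i(IL_b)\otimes\C\theta_b$, and the composition is multiplication by $\theta(y+b)$. If this is nonzero, then $H^i(IL_b)=0$ for $i\neq d+1$. In degree $d+1$, the first map is injective and the second is surjective. Dualizing gives (2).
\end{proof}

\subsection{Translates containing the singular locus}

\begin{proposition}\label{prop:surface}
The scheme $V(X)$ is Cohen--Macaulay of dimension two at $0$, and $K\neq\emptyset$.
\end{proposition}

\begin{proof}
We work near $b=0$. Let $G$ be a complex of free modules in degrees $0,\dots,d+1$ that computes $H^\bullet(IL_b)$ universally. Then $\cH^0(G^\vee)=\cO_{V(X)}$. Let $\vartheta_a$ be the section $\theta_{-a}$ of $LP_{-a}$, written in a flat frame of $P_{-a}$. Consider the maps
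\begin{equation}\label{eq:span}
\bigoplus_{a\in K}H_a\longrightarrow H^0(\omega_XL_b^{-1}),\qquad(\sigma_a)\longmapsto\sum\sigma_a(z)\,\vartheta_a(z-b).
\end{equation}
Their transposes form a map $\cH^{d+1}(G)\to\bigoplus H_a^*\otimes\cO$. By Proposition~\ref{prop:vanishing}, outside $V(Z)$ it is the inclusion of a subbundle, and $G$ has no other cohomology there. Let $\cH'$ be the saturation of its image.

By Lemma~\ref{lem:periods}(1), near a point of $X^\circ$ all the $\sigma_a$ are constant multiples of one generator of $\omega_X$. So the sum in \eqref{eq:span} is this generator times a function of $z-b$. Its vanishing at the points $a-y$ is therefore unchanged if we replace $(y,b)$ by $(y',b+y-y')$, with $y'\in Z$ near $y$. By Proposition~\ref{prop:vanishing}(2), the kernel of \eqref{eq:span} is locally constant in the directions $T_yZ$. The span of these directions contains $W$. Hence $\cH'$ is pulled back from a torsion-free sheaf on $T/W=\C^3$, and it has projective dimension at most $2\leq d$.

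Let $G'$ be the fiber of $G\to\cH'[-d-1]$. It is represented by a free complex in degrees $0,\dots,g-2$, and $\cH^0(G'^\vee)=\cO_{V(X)}$. It is exact outside $V(Z)$, which has codimension at least $g-2$ by Lemma~\ref{lem:local}(2). By \eqref{eq:AB}, $G'^\vee$ is a resolution of $\cO_{V(X)}$. Since $0\in V(X)\subseteq V(Z)$, the first claim follows. If $K$ were empty, this resolution would have length at most $g-3$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:form}
There is a closed untwisted three-form $\eta=s/\theta^2$ with nonzero period along $Z$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:periods}(3), it suffices to find a section of $\cL$ that is nonzero along $Z$. Suppose first that $K=\{0\}$. By \eqref{eq:socle} there is a nonzero $\sigma\in H_0$. For general $b$, the section $\sigma\theta_{-b}$ does not vanish at $-y\in Z$, by Proposition~\ref{prop:vanishing}(2). We conclude by Lemma~\ref{lem:periods}(1).

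Otherwise take $0\neq a\in K$, and let $\eta'=s'/\theta^2$ be the twisted form of Proposition~\ref{prop:vanishing}(1). Since $Z-a\subseteq X$, the function $\vartheta_a$ is singular along $Z$. As $Z$ is a complete intersection near $0$, we can write $\vartheta_a=\sum J_{ij}u_iu_j$ there, with $J$ symmetric. We claim that
\begin{equation}\label{eq:J}
J(0)=\operatorname{diag}(\lambda,\lambda,\lambda,\lambda').
\end{equation}
Let $\mathcal C$ be the tangent cone scheme of $V(X)$ at $0$. By Proposition~\ref{prop:surface} and Lemma~\ref{lem:local}(2), each of its components maps finitely onto the cone $\{q=0\}\subseteq T/W$. Since $X\subseteq\Sing\Theta$, the Cohen--Macaulay surface $V(X)$ has embedding dimension $g$ at $0$. Hence $\deg\mathcal C\geq g-1$.

The Hessians of $\theta$ and $\vartheta_a$ at all points of $Z$ vanish on $\mathcal C$. In particular the quadratic term of $\vartheta_a$ is $\lambda q$ for some $\lambda$. The cubic term of $\vartheta_a-\lambda\theta$ then has the form $t_3=l\cdot r+t_3'$, where $l$ is linear in $u_1,u_2,u_3$ and $t_3'\in(u_1,u_2,u_3)^2$. Differentiating the Hessians along $Z$ at $0$, we see that $\partial_wt_3$ vanishes on $\mathcal C$ for every $w\in W$. If $l\neq0$, these equations express the coordinates of $W$ in terms of $u_1,u_2,u_3$ wherever $l$ does not vanish. Then $\mathcal C$ maps birationally onto $\{q=0\}$ and $\deg\mathcal C=2$, a contradiction. So $l=0$, which proves \eqref{eq:J}.

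By \eqref{eq:even}, the involution $z\mapsto a-z$ shows that $s'/\vartheta_a^2$ is closed as well. Hence $d\varphi\wedge\eta'=0$ for $\varphi=\vartheta_a/\theta$. So for every $k\geq0$ the form $\varphi^k\eta'$ is closed, with values in $P_{-a}^{k+1}$. Shrinking the vanishing sphere, we find that its period at a point $y\in Z$ near $0$ is that of $\eta'$ multiplied by the mean value $h_k$ of $(u^tJ(y)u)^k$ on $S^3$. These mean values satisfy
\[
\sum_k(k+1)h_kt^k=\det(1-tJ(y))^{-1/2}.
\]
Periods are locally constant, so this series does not depend on $y$. By \eqref{eq:J} it equals
\[
\psi(t)=(1-\lambda t)^{-3/2}(1-\lambda't)^{-1/2}.
\]
Here $\lambda\neq0$, because a general point of $Z-a$ lies in $X^\circ$, so that $\det J\neq0$.

For every $n\geq1$, the sum $\sum_{\zeta^n=1}\zeta\psi(\zeta t)$ is nonzero. Indeed, at $t=1/\lambda$ the term with $\zeta=1$ has a singularity of order at least $3/2$, and the other terms of order at most $1/2$. Thus $h_k\neq0$ for some $k$ with $n\mid k+1$.

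Choose $n$ so that, for each of the finitely many possible subvarieties $F_\mu$, the bundle $P_a|_{F_\mu}$ has either infinite order or order dividing $n$. Lemma~\ref{lem:periods}(2), applied to the period of $\varphi^k\eta'$, now gives the required section of $\cL$.
\end{proof}

\subsection{Reducible intersections}

On a Jacobian $\theta$ is locally a determinant $\det M$, and $\eta$ plays the role of $\operatorname{tr}(M^{-1}dM)^3$. The identity \eqref{eq:PW} below is analogous to the Polyakov--Wiegmann formula for that form.

\begin{proposition}\label{prop:reducible}
For $b\in V(X)\setminus\{0\}$, at least two irreducible components of $\Theta\cap\Theta_b$ contain $Z$.
\end{proposition}

\begin{proof}
Let $\eta=s/\theta^2$ be as in Proposition~\ref{prop:form}. Consider the Koszul complex $\mathcal K^i=\Omega_A^i\otimes L^iP_b|_\Theta$, with differential $d\theta\wedge$. The singular locus has codimension three in $\Theta$. So $\mathcal K^\bullet$ is exact in degrees less than three, and the associated subvarieties of $\cH^3(\mathcal K^\bullet)$ are $d$-dimensional components of $\Sing\Theta$. The singular scheme is generically reduced along them, and $\theta_b$ vanishes on them. Hence $\theta_b$ annihilates $\cH^3(\mathcal K^\bullet)$.

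Closedness of $\eta$ gives $d\theta\wedge s=0$ on $\Theta$, so $\theta_bs$ is locally a boundary. Since $H^1(\mathcal K^1)=H^2(\mathcal K^0)=0$, it is globally a boundary. As $H^1(L_b)=0$, there is a two-form $\zeta$ with coefficients in $H^0(A,LL_b)$ such that $\theta_bs=d\theta\wedge\zeta$ on $\Theta$. Then $\theta_bs/\theta^3+\frac12d(\zeta/\theta^2)$ has at most a double pole. On the universal cover this says that
\[
\frac{\theta_b}{\theta}\,s+\frac12d\zeta-\frac{d\theta}{\theta}\wedge\zeta=\rho
\]
for a three-form $\rho$ with coefficients in $H^0(LL_b)$.

Pull this back by $z\mapsto-b-z$. By \eqref{eq:even}, the forms $\zeta,\rho,s$ become $\zeta,-\rho,-t_b^*s$, so
\[
-\frac{\theta}{\theta_b}\,t_b^*s+\frac12d\zeta-\frac{d\theta_b}{\theta_b}\wedge\zeta=-\rho .
\]
Adding the two equations and dividing by $\theta\theta_b$ gives
\begin{equation}\label{eq:PW}
t_b^*\eta-\eta=d\Bigl(\frac{\zeta}{\theta\theta_b}\Bigr).
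\end{equation}

By Mayer--Vietoris, the class of $\eta$ extends to the complement of $\Theta\cap\Theta_b$. So its boundary in $H^4_\Theta(A)=H_{2g-4}(\Theta)$ is a linear combination of the components of $\Theta\cap\Theta_b$. Suppose that only one of them contains $Z$. In a small ball around a general point of $Z$, this combination is then a multiple of the principal divisor of $\theta_b|_\Theta$, so it is homologous to zero there. Hence the period of $\eta$ along $Z$ vanishes, a contradiction.
\end{proof}

\subsection{Conclusion}\label{sec:concl}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Teixidor i Bigas \cite{T1,T2} proved that $\mathcal J_g\cap\tn$ is irreducible of dimension $3g-4$. She also proved that its general member has exactly one vanishing theta null, which is a base point free pencil. By Propositions~\ref{prop:quartic} and~\ref{prop:smooth}, $\tn^3$ has dimension $3g-4$ at such a point.
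\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition (2) implies (3) by \eqref{eq:normal} and the Morse lemma. Conversely, the germ $(\Theta,p)$ determines $\operatorname{rk}q$, and it determines the residual function $f$ up to a unit and a change of coordinates. So (3) implies (2). Condition (1) implies (2) by Proposition~\ref{prop:quartic}, since every component of $W^1_{g-1}$ has dimension at least $g-4$.

Assume (2). It is enough to show that $A$ is a Jacobian: then $p$ is a pencil by Riemann's singularity theorem, and it is base point free by Proposition~\ref{prop:quartic}. We argue as in \cite[Section 3]{GS}.

By Proposition~\ref{prop:surface}, $V(X)$ contains an irreducible curve $\Gamma$ through $0$ that is not an abelian subvariety. Apply Proposition~\ref{prop:reducible} along $\Gamma$. After a finite base change $t\mapsto b(t)$ of an open part of $\Gamma$, we can write the pullback of $\Theta_{b(t)}$ to $\widetilde\Theta$ as $D_t+D'_t$. Here $D_t$ and $D'_t$ are algebraic families of effective divisors, and each has a nonexceptional component whose image contains $Z$.

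By Theorem~\ref{thm:known}(5), there are maps $c,c'$ to $A$ with $\cO(D_t-D_s)=P_{c(t)-c(s)}$ and $\cO(D'_t-D'_s)=P_{c'(t)-c'(s)}$. We may normalize them so that $c+c'=b$, and by symmetry assume that $c'$ is not constant. Let $F$ be the abelian subvariety generated by the differences $c'(s)-c'(t)$. By Theorem~\ref{thm:known}(5) again, $D_t+D'_s$ is cut out by $\theta_{b(t)+c'(s)-c'(t)}$ for general $s$ and $t$. So the image $Y\subseteq\Theta$ of any nonexceptional component of $D_t$ satisfies
\[
Y+b(t)+c'(s)-c'(t)\subseteq\Theta\qquad\text{for all }s.
\]
If some such $Y$ is not invariant under $F$, then $\Theta$ is the sum of $Y$ and a curve, and $A$ is a Jacobian by Theorem~\ref{thm:known}(4).

Suppose instead that all of them are invariant. The ample divisor $\Theta$ contains only finitely many $F$-invariant prime divisors, so $D_t$ and $c$ are constant. Then $F$ is generated by $\Gamma$, so $\dim F\geq2$. Taking $Y\supseteq Z$, we get $F\subseteq V(Z)$. This contradicts Lemma~\ref{lem:local}(2).
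\end{proof}

\begin{example}\label{ex}
For every $g\geq6$ we construct an indecomposable ppav that is not a Jacobian, and that has a vanishing theta null $p$ of rank three with $\dim_p\Sing\Theta\geq g-4$.

Let $C$ be a very general hyperelliptic curve of genus $h=g-1$, with Weierstrass points $w_i$. Put $\kappa=g^1_2+w_1+\dots+w_{h-3}$ and $\alpha=w_1-w_2$, so that $h^0(\kappa)=2$ and $h^0(\kappa+\alpha)=3$. Choose a period matrix $\tau_C$ for which $\alpha\in\frac12\mathbb Z^h$. Let $A$ have period matrix
\[
\begin{pmatrix}\tau_1&\alpha^t\\ \alpha&\tau_C\end{pmatrix},\qquad \operatorname{Im}\tau_1>0 .
\]
The only elliptic curve in $A$ has degree two, so $A$ is indecomposable.

Let $t_0(z)$ be the theta function of $C$ with characteristic $\kappa$, and let $t_1(z)=t_0(z+\alpha)$. Then $A$ has the even theta function
\[
\theta(x,z)=\sum_{n\in\mathbb Z}e^{\pi in^2\tau_1+2\pi inx}\,t_0(z+n\alpha)=s_0(x)t_0(z)+s_1(x)t_1(z),
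\]
where $s_0(0)=\sum_k(-1)^ke^{4\pi ik^2\tau_1}\neq0$. Since $t_1$ vanishes to order three, the origin is a vanishing theta null of rank three. Both $t_0$ and $t_1$ are singular along $g^1_2+w_2+W_{h-4}-\kappa$, which contains $0$. As $x$ is arbitrary, $\dim_0\Sing\Theta\geq g-4$.

Moreover, both $t_0$ and $t_1$ vanish on $Y=g^1_2+W_{h-3}-\kappa$. So $\theta$ vanishes on the germ $\C\times Y$, which is smooth, symmetric and tangent to $W$. Hence $f_4|_W=0$. If $A$ were a Jacobian, Proposition~\ref{prop:quartic} would give a pencil of degree two on the curve. The curve would also be bielliptic, since $A$ contains an elliptic curve of degree two. This is impossible in genus at least four.
\end{example}

\begin{thebibliography}{FGSM}
\small
\bibitem[AC]{AC} D.~Agostini and L.~Chua, \emph{On the Schottky problem for genus five Jacobians with a vanishing theta null}, arXiv:1905.09366.
\bibitem[AM]{AM} A.~Andreotti and A.~Mayer, \emph{On period relations for abelian integrals on algebraic curves}, Ann. Scuola Norm. Sup. Pisa 21 (1967).
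\bibitem[Ax]{Ax} J.~Ax, \emph{Some topics in differential algebraic geometry I: analytic subgroups of algebraic groups}, Amer. J. Math. 94 (1972).
\bibitem[Ch]{Chen} Y.~Chen, \emph{Generic vanishing subschemes of codimension three}, arXiv:2609.15391.
\bibitem[CH]{CH} H.~Clemens and C.~Hacon, \emph{Deformations of the trivial line bundle and vanishing theorems}, Amer. J. Math. 124 (2002).
\bibitem[De]{Deb} O.~Debarre, \emph{Sur les vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier en codimension 3}, Duke Math. J. 57 (1988).
\bibitem[DM]{DM} B.~Dirks and M.~Musta\c{t}\u{a}, \emph{Minimal exponents of hyperplane sections: a conjecture of Teissier}, J. Eur. Math. Soc. 25 (2023).
\bibitem[EL]{EL} L.~Ein and R.~Lazarsfeld, \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. 10 (1997).
\bibitem[FGSM]{FGSM} H.~Farkas, S.~Grushevsky and R.~Salvati Manni, \emph{An explicit solution to the weak Schottky problem}, arXiv:1710.02938.
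\bibitem[GL]{GL} M.~Green and R.~Lazarsfeld, \emph{Higher obstructions to deforming cohomology groups of line bundles}, J. Amer. Math. Soc. 4 (1991).
\bibitem[GSM]{GSM} S.~Grushevsky and R.~Salvati Manni, \emph{Jacobians with a vanishing theta-null in genus 4}, Israel J. Math. 164 (2008).
\bibitem[GS]{GS} S.~Grushevsky and A.~Shatsila, \emph{The $\Gamma_{00}$ conjecture and hyperelliptic Jacobians}, arXiv:2612.06158.
\bibitem[HJ]{HJ} S.~Huang and Z.~Jiang, \emph{GV-subschemes and hyperelliptic Jacobians}, arXiv:2611.15799.
\bibitem[Ke]{Kem} G.~Kempf, \emph{On the geometry of a theorem of Riemann}, Ann. of Math. 98 (1973).
\bibitem[MeP]{MeP} F.~Meng and M.~Popa, \emph{Generic vanishing and singularities of theta divisors}, arXiv:2611.24361.
\bibitem[MuP]{MP} M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge ideals}, Mem. Amer. Math. Soc. 262 (2019).
\bibitem[PP]{PP} G.~Pareschi and M.~Popa, \emph{Generic vanishing and minimal cohomology classes on abelian varieties}, Math. Ann. 340 (2008).
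\bibitem[PS]{PS} M.~Popa and C.~Schnell, \emph{Generic vanishing theory via mixed Hodge modules}, Forum Math. Sigma 1 (2013).
\bibitem[Sa]{Sai} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).
\bibitem[S1]{Sch1} S.~Schreieder, \emph{Theta divisors with curve summands and the Schottky problem}, Math. Ann. 365 (2016).
\bibitem[S2]{Sch2} S.~Schreieder, \emph{Decomposable theta divisors and generic vanishing}, Int. Math. Res. Not. (2017).
\bibitem[T1]{T1} M.~Teixidor i Bigas, \emph{Half-canonical series on algebraic curves}, Trans. Amer. Math. Soc. 302 (1987).
\bibitem[T2]{T2} M.~Teixidor i Bigas, \emph{The divisor of curves with a vanishing theta-null}, Compositio Math. 66 (1988).
\end{thebibliography}

\end{document}
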